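\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\fq}{\mathfrak q}

\begin{document}
\title[Theta functions and fractional parts of cubic forms]{Large deviations of theta functions and small fractional parts of diagonal cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11J54, 11L15, 11N35, 11F27}

\begin{abstract}
We show that every real diagonal cubic form in $s=2$, $3$ or $4$ variables comes within $N^{-s/4-1/400}$ of an integer at a non-zero integer point of $[0,N]^s$, once $N$ is large. For one variable we obtain the exponent $1/4+1/2800$. This improves the exponent $s/4$ of Cook and Danicic. The main tool is a large deviation inequality for prime dilates of theta functions, which we deduce from Young's large sieve for rational numbers.
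\end{abstract}
\maketitle

\section{Introduction}

A real polynomial without constant term should take values very close to an integer at small integer points, whatever its coefficients are. For diagonal forms this is measured as follows. Write $\|\cdot\|$ for the distance to the nearest integer, and call $\sigma$ an \emph{admissible exponent for $s$ variables and degree $k$} if
\begin{equation}\label{def}
\min_{\substack{0\le n_1,\dots,n_s\le N\\ (n_1,\dots,n_s)\ne 0}}\|\alpha_1n_1^k+\dots+\alpha_sn_s^k\|\ll_\epsilon N^{-\sigma+\epsilon}
\end{equation}
holds uniformly in $\alpha_1,\dots,\alpha_s\in\R$.

For $s=1$, it is conjectured that Dirichlet's exponent $1$ is admissible in every degree. For squares, Heilbronn \cite{heil} obtained $1/2$ and Zaharescu \cite{zah} obtained $4/7$. Danicic \cite{dan} proved in 1957 that $2^{1-k}$ is admissible in degree $k$, and Cook \cite{cook} extended this in 1972 to the exponent $s2^{1-k}$ for $s\le 2^{k-1}$. For $k\ge6$ these results have been superseded through smooth Weyl sums and Vinogradov's mean value theorem; see Baker \cite{baker}, who also lists the records in low degree. For cubic forms in at most four variables, the best published exponent is still $s/4$.

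It is easy to see where this exponent comes from. Fix a non-zero smooth function $w\ge0$ supported in $[1/2,1]$, and put
\[
S(\xi)=\sum_{n}w(n/N)e(\xi n^3).
\]
If the form stays further than about $1/K$ from the integers, then Fourier analysis gives
\begin{equation}\label{fourier}
\sum_{k\le K}|S(k\alpha_1)\cdots S(k\alpha_s)|\gg N^s.
\end{equation}
On the minor arcs Weyl's inequality reads $S(\xi)\ll N^{3/4+\epsilon}$, and this contradicts \eqref{fourier} only for $K<N^{s/4}$. Poisson summation leads to the same bound for $S(\xi)$. Heath-Brown \cite{hb} went below $3/4$ with the $q$-analogue of van der Corput's method, when $\xi$ has a good rational approximation whose denominator factors suitably. Under the $abc$-conjecture this covers quadratic irrationals. No such approximations are known to exist for general $\xi$.

In this paper we exploit the average over $k$ in \eqref{fourier}. One differencing step expresses $|S(k\alpha)|^2$ as a sum of values of the theta function, and Weyl's bound amounts to estimating these values one at a time. By positivity, the differences can be restricted to multiples of an auxiliary prime $p$. We show that the resulting sum over $p$ has cancellation, except on a set of points which is too small to matter when $K$ is a power of $N$.

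\begin{theorem}\label{main}
Let $1\le s\le4$, and put
\[
\sigma_1=\frac14+\frac1{2800},\qquad \sigma_s=\frac s4+\frac1{400}\quad(s=2,3,4).
\]
There is an absolute constant $N_0$ such that, for all $N\ge N_0$ and all $\alpha_1,\dots,\alpha_s\in\R$, the inequality
\[
\|\alpha_1n_1^3+\dots+\alpha_sn_s^3\|\le N^{-\sigma_s}
\]
has a solution in integers $0\le n_1,\dots,n_s\le N$, not all zero.
\end{theorem}

\noindent\textbf{Remarks.}
\begin{itemize}
\item The gain is small, and the conjectured exponent $1$ for $s=1$ remains far out of reach. For $s=4$ the exponent now exceeds $1$.
\item If the $\alpha_i$ are algebraic irrationals, the proof also gives a solution of $\|\sum\alpha_in_i^3-\beta\|\le N^{-\sigma_s}$ for every real $\beta$, with $N_0$ depending on the $\alpha_i$. See Remark \ref{inhom}.
\end{itemize}

The proof rests on the following large deviation inequality. For $\tau$ in the upper half-plane $\HH$, let
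\[
\theta(\tau)=\sum_{m\in\Z}e(m^2\tau),\qquad \Theta(\tau)=(\im\tau)^{1/4}\theta(\tau),\qquad
\hgt(\tau)=\max_{(u,v)\in\Z^2\setminus\{0\}}\frac{\im\tau}{|u\tau+v|^2}.
\]
For $L\ge2$, let $\Theta_L(\tau)$ be $\Theta(\tau)$ if $\hgt(\tau)\le L^2$, and $0$ otherwise. We write $\mu$ for the hyperbolic area measure.

\begin{theorem}\label{dev}
Let $r\ge2$ be an integer, $L\ge2$, $P\ge L^9$ and $y=L^{-1}P^{-2r}$. For distinct primes $\ell_1,\ell_2\in(L,2L]$, put
\begin{equation}\label{Bdef}
B_{\ell_1,\ell_2}(\tau)=\sup_{\beta\in\R}\Big|\sum_{P<p\le2P}e(\beta p^3)\,\Theta_L(p\ell_1\tau)\overline{\Theta_L(p\ell_2\tau)}\Big|.
\end{equation}
There is a constant $C_r$, depending only on $r$, such that the set
\[
\mathcal E=\{\tau\in\Z\backslash\HH:\ y/2\le\im\tau\le2y,\ \ \hgt(\tau)\le L^2,\ \ B_{\ell_1,\ell_2}(\tau)>C_rP/L\}
\]
satisfies $\mu(\mathcal E)\ll_{r,\epsilon}L^{2r+9}P^{r+3+\epsilon}$.
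\end{theorem}

From it we deduce a mean square estimate beyond Weyl's bound. Given $K$ and $N$, define
\[
Q(\alpha)=\min_{q\ge1}\big(q+KN^3\|q\alpha\|\big).
\]

\begin{theorem}\label{ms}
Let either $N^{1/4}\le K\le N^2$ and $\eta=1/1360$, or $N^{1/2}\le K\le N^2$ and $\eta=1/390$. Then, uniformly in $\alpha\in\R$,
\[
\frac1K\sum_{k\le K}|S(k\alpha)|^2\ll_\epsilon N^{3/2-\eta+\epsilon}+N^{2+\epsilon}Q(\alpha)^{-2/3}.
\]
\end{theorem}

\noindent\textbf{Remarks.}
\begin{itemize}
\item The strip in Theorem \ref{dev} has measure $\asymp LP^{2r}$. For large $r$ and small $L$, the bound for $\mu(\mathcal E)$ is close to the square root of this. We need that strength, and it comes from the optimal large sieve of Young \cite{young}.
\item Bounding an exceptional set by applying a large sieve to products of many small primes is an idea of Linnik \cite{linnik}. Restricting differences to multiples of a parameter is familiar from van der Corput's method, as in \cite{hb}. For the description of quadratic Weyl sums as automorphic functions, see Marklof \cite{mark}.
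\item In the application, $\mathcal E$ is allowed to have measure somewhat larger than $N$, while there are fewer than $KN$ sample points. The method therefore says nothing about a single cubic Weyl sum.
\end{itemize}

\begin{remark}[Notation]
We put $e(z)=e^{2\pi iz}$. The letters $p$ and $\ell$ denote primes, and $p\sim P$ means $P<p\le2P$. We write $A\lesssim B$ if $A\ll_\epsilon N^\epsilon B$ for every $\epsilon>0$. Implied constants may depend on $w$, $r$ and $\epsilon$, but never on the coefficients $\alpha,\alpha_i$.
\end{remark}

\section{Preliminaries}

\subsection{The theta function}
It is immediate from the definition that
\begin{equation}\label{htdet}
\hgt(\gamma\tau)\le(\det\gamma)\hgt(\tau)
\end{equation}
for every integer matrix $\gamma$ of positive determinant. In particular $\hgt$ is $SL_2(\Z)$-invariant, and it equals $\im\tau$ on the standard fundamental domain. Since $\theta$ is a modular form of weight $1/2$ on $\Gamma_0(4)$, holomorphic at the cusps, we have
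\begin{equation}\label{thetabd}
\Theta(\tau)\ll\hgt(\tau)^{1/4},\qquad \Theta_L(\tau)\ll L^{1/2}.
\end{equation}
For odd primes $\ell_1\ne\ell_2$, put $M=4\ell_1\ell_2$ and
\[
\Psi(\tau)=\Theta(\ell_1\tau)\overline{\Theta(\ell_2\tau)},\qquad \Psi_L(\tau)=\Theta_L(\ell_1\tau)\overline{\Theta_L(\ell_2\tau)}.
\]
The form $\theta(\ell\tau)$ has level $4\ell$ and character $(\frac{4\ell}{\cdot})$; see \cite[\S1]{shim}. Moreover $\hgt(\ell\tau)$ is $\Gamma_0(\ell)$-invariant. Hence, if $\psi$ is the real character $(\frac{M}{\cdot})$ modulo $M$, then
\begin{equation}\label{auto}
\Psi_L(\gamma\tau)=\psi(d)\Psi_L(\tau)\qquad\text{for }\gamma=\begin{pmatrix}*&*\\c&d\end{pmatrix}\in\Gamma_0(M).
\end{equation}

\begin{lemma}\label{nbrs}
If $\hgt(z)<p$ and $Y\ge1$, then $\hgt((z+b)/p)\ge Y$ for $O(1+p/Y)$ residues $b$ modulo $p$.
\end{lemma}

\begin{proof}
For each such $b$ there is $(u,v)\ne0$ with $v\equiv ub\pmod p$ and $|uz+v|^2\le pY^{-1}\im z$. If $p\mid u$, then $p\mid v$, and the vector $(u,v)/p$ shows that $\hgt(z)\ge pY$, which is false. So $p\nmid u$, and we may take $(u,v)$ primitive. This vector determines $b$. It lies in a centred ellipse of area $\pi p/Y$, and such an ellipse contains $O(1+p/Y)$ primitive points.
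\end{proof}

\subsection{The large sieve for rationals}
The next lemma is the dual form of \cite[Theorem 1.3]{young}.

\begin{lemma}[Young]\label{ls}
Let $A,R\ge1$, and let complex numbers $a(\chi)$ be given for the primitive Dirichlet characters $\chi$ of conductor at most $A$. Then
\[
\sum_{\substack{c\ge1,\ d\ne0\\(c,d)=1,\ |cd|\le R}}\Big|\sum_\chi a(\chi)\chi(d)\overline{\chi}(c)\Big|^2\ll_\epsilon(A^2+R)^{1+\epsilon}\sum_\chi|a(\chi)|^2.
\]
\end{lemma}

To arrange that only square-free moduli occur, we use the following inequality.

\begin{lemma}\label{newton}
Let $E_r$ be the $r$-th elementary symmetric function of finitely many complex numbers $x_j$. Then
\[
\Big|\sum_jx_j\Big|\ll_r|E_r|^{1/r}+\Big(\sum_j|x_j|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\pi_i=\sum_jx_j^i$ and $\rho=(\sum_j|x_j|^2)^{1/2}$, so that $|\pi_i|\le\rho^i$ for $i\ge2$. We may assume that $|\pi_1|\ge\rho$. By Newton's identities, $r!E_r-\pi_1^r$ is a fixed linear combination of monomials of weight $r$ in the $\pi_i$, each containing some $\pi_i$ with $i\ge2$. It is therefore $O_r(\rho^2|\pi_1|^{r-2})$. Thus either $|\pi_1|\ll_r\rho$ or $|\pi_1|^r\le2\,r!\,|E_r|$.
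\end{proof}

\subsection{Cubic Weyl sums and congruences}
In this subsection $1\le K\le N^2$.

\begin{lemma}\label{count}
For $R>0$,
\[
\#\Big\{1\le n\le R:\ \|n\alpha\|\le\frac R{KN^3}\Big\}\ll\frac{R^2}{KN^3}+\frac R{Q(\alpha)}.
\]
\end{lemma}

\begin{proof}
The lattice $\{(n,KN^3(n\alpha-a)):n,a\in\Z\}$ has covolume $KN^3$, and its non-zero vectors have length $\gg Q(\alpha)$. The right side is the standard bound for the number of its non-zero points in $[-R,R]^2$.
\end{proof}

Let $S(q,a)=\sum_{n=1}^qe(an^3/q)$. By \cite[Theorems 4.1 and 4.2]{vau}, for $(a,q)=1$, $\beta\in\R$ and $X\ge1$ we have $S(q,a)\ll q^{2/3}$ and
\begin{equation}\label{vaughan}
\sum_{n\le X}e\Big(\Big(\frac aq+\beta\Big)n^3\Big)=\frac{S(q,a)}q\int_0^Xe(\beta u^3)\,du+O\big(q^{1/2+\epsilon}(1+X^3|\beta|)^{1/2}\big).
\end{equation}
Put $\fq(\xi)=\min_{q\ge1}(q+N^3\|q\xi\|)$. Dirichlet's theorem gives $\fq(\xi)\le2N^{3/2}$, and clearly $\fq(k\alpha)\le Q(\alpha)$ for $k\le K$.

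\begin{lemma}\label{major}
We have
\begin{equation}\label{pointwise}
S(\xi)\ll N\fq(\xi)^{-1/3}+\fq(\xi)^{1/2+\epsilon}
\end{equation}
and
\begin{equation}\label{avq}
\frac1K\sum_{k\le K}\fq(k\alpha)^{-1}\lesssim N^{-3/2}+Q(\alpha)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $q$ attain the minimum in $\fq(\xi)$, let $a$ be the integer nearest to $q\xi$, and put $\beta=\xi-a/q$. Then $(a,q)=1$ by minimality, and $\fq(\xi)=q(1+N^3|\beta|)$. Now \eqref{pointwise} follows from \eqref{vaughan} by partial summation.

If $\fq(k\alpha)\le R$, then $k$ divides some $n\le KR$ with $\|n\alpha\|\le R/N^3$. For $R\ll N^{3/2}$, Lemma \ref{count} and the divisor bound show that there are $\lesssim KR^2N^{-3}+KR/Q(\alpha)$ such $k$. Summing over dyadic values of $R$ gives \eqref{avq}.
\end{proof}

The last lemma is needed only for $s=4$.

\begin{lemma}\label{cong}
For any $q\ge1$ and any integers $a_1,\dots,a_4$, the congruence $\sum a_in_i^3\equiv0\pmod q$ has a non-zero solution with $0\le n_i\ll q^{9/10}$.
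\end{lemma}

\begin{proof}
First let $q$ be square-free and coprime to $a_1a_2a_3a_4$, and let $\rho(q)$ be the number of solutions modulo $q$. As $|S(p,a)|\le2\sqrt p$ for $p\nmid a$, we have $|\rho(p)-p^3|\le16p^2$. Also $\rho(p)\ge1$, so $\rho(q)\gg q^{3-\epsilon}$. Moreover $S(f,a)\ll f^{1/2+\epsilon}$ when $f\mid q$ and $(a,f)=1$. By orthogonality and \eqref{vaughan} with $\beta=0$, the number of solutions with $1\le n_i\le X$ is
\[
\frac{X^4\rho(q)}{q^4}+O\Big(q^{\epsilon-1}\sum_{f\mid q}f^{3/2}(Xf^{-1/2}+f^{1/2})^3\Big)
=\frac{X^4\rho(q)}{q^4}+O\big(q^{2\epsilon}(X^3/q+q^2)\big).
\]
This is positive if $X=q^{4/5}$ and $q$ is large. For bounded $q$ we take $(q,0,0,0)$. So in this case there is a solution of size $O(q^{4/5})$.

Next let $q$ be any square-free number. If $(a_i,q)\ge q^{1/10}$ for some $i$, take $n_i=q/(a_i,q)$ and set the other variables equal to zero. Otherwise $q'=(a_1a_2a_3a_4,q)\le q^{2/5}$. Multiplying a solution modulo $q/q'$ by $q'$ then gives a solution of size $O(q^{22/25})$.

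Finally, write a general $q$ as $q_0q_1$, with $q_0$ square-free, $q_1$ square-full and $(q_0,q_1)=1$. There is a positive integer $t\le q_1^{1/2}$ with $q_1\mid t^3$, and we multiply a solution modulo $q_0$ by $t$.
\end{proof}

\section{Proof of Theorem \ref{dev}}

By \eqref{thetabd} we have $\Psi_L\ll L$ and $B_{\ell_1,\ell_2}\ll PL$. If $L$ is bounded, a large $C_r$ makes $\mathcal E$ empty. So we may assume that $L$ is large. Note that $p\nmid M$ for $p\sim P$.

\subsection{Unfolding}
Let $\mathcal D$ be the fundamental domain for $\Gamma_0(M)$ consisting of the points $z$ with $|\re z|\le1/2$ whose imaginary part is maximal in their orbit. Then $\mu(\mathcal D)\ll L^2$, and
\begin{equation}\label{unfold}
\mu(\mathcal E)=\int_{\mathcal D}\mathcal N(z)\,d\mu(z),\qquad \mathcal N(z)=\#\{\gamma\in\Gamma_\infty\backslash\Gamma_0(M):\gamma z\in\mathcal E\},
\end{equation}
where $\Gamma_\infty$ is the stabiliser of $\infty$. Fix $z\in\mathcal D$ with $\mathcal N(z)>0$, so that $\hgt(z)\le L^2$, and write $y_0=\im z$. We claim that
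\begin{equation}\label{y0}
L^{-6}\ll y_0\le L^2.
\end{equation}
The upper bound is clear. For the lower bound, write $z=\gamma_0z'$ with $\gamma_0\in SL_2(\Z)$ and $z'$ in the standard fundamental domain. The cosets of $\Gamma_0(M)$ are indexed by their bottom rows in $\mathbb P^1(\Z/M\Z)$, so $\Gamma_0(M)\gamma_0$ contains a matrix $\gamma_1$ whose bottom row is $O(M)$. Hence $y_0\ge\im\gamma_1z'\gg(M^2\im z')^{-1}\gg L^{-6}$.

Suppose that $\gamma z\in\mathcal E$, and let $(c,d)$ be the bottom row of $\gamma$. Since $2y\le2L^{-9}<y_0$, we have $c\ne0$, and we normalise so that $c\ge1$. Also $d\ne0$, because $(d,M)=1$. From $|cz+d|^2\le2y_0/y$ we get $c\ll(y_0y)^{-1/2}$ and $d\ll c+(y_0/y)^{1/2}$. Therefore
\begin{equation}\label{cd}
1\le|cd|\ll(1+y_0^{-1})y^{-1}\ll L^7P^{2r}.
\end{equation}
If $p\nmid c$ and $cb\equiv d\pmod p$, then
\[
\begin{pmatrix}p&0\\0&1\end{pmatrix}\begin{pmatrix}a&a'\\c&d\end{pmatrix}
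=\begin{pmatrix}pa&a'-ab\\c&(d-cb)/p\end{pmatrix}\begin{pmatrix}1&b\\0&p\end{pmatrix},
\]
and the first matrix on the right lies in $\Gamma_0(M)$. So \eqref{auto} gives
\begin{equation}\label{local}
\Psi_L(p\gamma z)=\psi(d)\psi(p)F_p(d\overline c),\qquad\text{where}\quad F_p(b)=\Psi_L\Big(\frac{z+b}p\Big).
\end{equation}
The sign $\psi(d)$ does not depend on $p$, and $F_p(d\overline c)$ depends only on the reduction modulo $p$ of the rational number $d/c$. This is the reason for using a product of two theta functions. A single one would produce a Jacobi symbol involving both $p$ and $c$, which Lemma \ref{ls} does not allow.

\subsection{The local functions}
\begin{lemma}\label{locest}
For $p\sim P$ we have
\[
\sum_{b\bmod p}|F_p(b)|^2\ll p\log P,\qquad \sum_{b\bmod p}F_p(b)\ll\frac pL.
\]
\end{lemma}

\begin{proof}
Put $h_i(b)=\hgt(\ell_i(z+b)/p)$. By \eqref{htdet} we have $\hgt(\ell_iz)\le2L^3<p$ and $h_i(b)\le2pL^3$. By Lemma \ref{nbrs}, $h_i(b)\ge Y$ for $O(1+p/Y)$ values of $b$. Now $F_p(b)$ vanishes unless $h_1(b),h_2(b)\le L^2$, and $|F_p(b)|^2\ll h_1(b)+h_2(b)$ by \eqref{thetabd}. A dyadic decomposition gives the first estimate.

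In the same way, with $Y$ running over powers of $2$,
\[
\sum_{b\bmod p}\Big|\Psi\Big(\frac{z+b}p\Big)-F_p(b)\Big|\ll\sum_{L^2/2\le Y\le2pL^3}Y^{1/2}\Big(1+\frac pY\Big)\ll(pL^3)^{1/2}+\frac pL\ll\frac pL.
\]
It remains to sum $\Psi$ itself. Opening the two theta series and summing over $b$, we find
\[
\sum_{b\bmod p}\Psi\Big(\frac{z+b}p\Big)\ll(pLy_0)^{1/2}\sum_{\ell_1j_1^2\equiv\ell_2j_2^2\ (\mathrm{mod}\ p)}\exp\Big(-\frac{2\pi y_0}p(\ell_1j_1^2+\ell_2j_2^2)\Big).
\]
The solutions $(j_1,j_2)$ of the congruence form a union of at most two lattices. Since $\ell_1\ell_2$ is not a square, each non-zero solution satisfies $\ell_1j_1^2+\ell_2j_2^2\ge|\ell_1j_1^2-\ell_2j_2^2|\ge p$. By packing, there are $O(1+t)$ solutions with $\ell_1j_1^2+\ell_2j_2^2\le tp$, so the last sum is $O(1+1/y_0)$. By \eqref{y0} the right side is $O(p^{1/2}L^{7/2})$, which is $O(p/L)$ because $p\ge L^9$.
\end{proof}

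We expand $F_p$ on $(\Z/p\Z)^\times$ in multiplicative characters. By Lemma \ref{locest}, Parseval's identity and the bound $F_p(0)\ll L$, we obtain
\[
F_p(b)=O(1/L)+\sum_{\chi\ne\chi_0}a_p(\chi)\chi(b)\quad(p\nmid b),\qquad \sum_{\chi\ne\chi_0}|a_p(\chi)|^2\ll\log P.
\]
Put
\[
f_p(c,d)=\psi(p)\sum_{\chi\ne\chi_0}a_p(\chi)\chi(d)\overline\chi(c).
\]
Then $f_p(c,d)\ll L$. By \eqref{cd}, only $O_r(1)$ primes $p\sim P$ divide $cd$. Hence \eqref{local} gives, uniformly in $\beta$,
\begin{equation}\label{expand}
\sum_{p\sim P}e(\beta p^3)\Psi_L(p\gamma z)=\psi(d)\sum_{p\sim P}e(\beta p^3)f_p(c,d)+O_r(P/L).
\end{equation}

\subsection{Applying the large sieve}
Let $n$ run over the products of $r$ distinct primes $p\sim P$, and put
\[
f_n=\prod_{p\mid n}f_p,\qquad t(n)=\sum_{p\mid n}p^3\le8rP^3.
\]
We apply Lemma \ref{newton} to the sum on the right of \eqref{expand}, noting that $(\sum_p|f_p|^2)^{1/2}\ll LP^{1/2}\le P/L$. If $C_r$ is large enough, it follows that for each $\gamma z\in\mathcal E$ there is a $\beta$ with
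\[
\Big|\sum_ne(\beta t(n))f_n(c,d)\Big|\ge(P/L)^r.
\]
The Cauchy--Schwarz inequality removes the dependence on $\beta$:
\[
(P/L)^{2r}\le8rP^3\sum_{t}\Big|\sum_{n:\,t(n)=t}f_n(c,d)\Big|^2.
\]
Each $f_n(c,d)$ is a linear combination of the functions $\chi(d)\overline\chi(c)$, with $\chi$ primitive modulo $n\le(2P)^r$. The coefficients do not depend on $(c,d)$, and the squares of their absolute values have sum $O((\log P)^r)$. We sum over the pairs $(c,d)$ counted by $\mathcal N(z)$, and use \eqref{cd} and Lemma \ref{ls} for each $t$. As there are $O(P^r)$ values of $n$ in all, we get
\[
\mathcal N(z)\,(P/L)^{2r}\ll P^{3+\epsilon}\cdot L^7P^{2r}\cdot P^r.
\]
Thus $\mathcal N(z)\ll L^{2r+7}P^{r+3+\epsilon}$, and the theorem follows from \eqref{unfold}. \qed

\section{Proof of Theorem \ref{ms}}

We may assume that $N$ is large. Write $Q=Q(\alpha)$. If $Q\le N^{3/2-\eta}$, the theorem follows from Lemma \ref{major}, H\"older's inequality and the bound $\fq(k\alpha)\le Q$. So assume that $Q>N^{3/2-\eta}$. For an integer $r\ge2$, set
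\[
P=N^{2/(2r-1)},\qquad L=N^{2\eta},\qquad G=PL,\qquad y=\frac1{GN^2}=\frac1{LP^{2r}},
\]
and
\[
W=L^{2r+12}P^{r+4}=NL^{2r+12}P^{9/2}.
\]
In \S\ref{choice} we choose $r$ so that
\begin{equation}\label{cond}
L^9\le P,\qquad W\le\min(KN,N^{3/2-\eta}).
\end{equation}
In particular $Q\ge W\ge NGL$. Our aim is the estimate
\begin{equation}\label{aim}
\sum_{k\le K}|S(k\alpha)|^2\lesssim KN^{3/2}L^{-1/2}.
\end{equation}
Throughout this section $g$ runs over the products $p\ell$ with $p\sim P$ and $\ell\sim L$. Thus $G<g\le4G$ and $\sum_g1/g\gg(\log N)^{-2}$.

\subsection{Differencing}
Split $S(\xi)$ into residue classes modulo $2g$ and apply the Cauchy--Schwarz inequality. Two integers in the same class can be written as $m\pm gj$, and the difference of their cubes is $6gjm^2+2g^3j^3$. Hence
\begin{equation}\label{diff}
\frac{|S(\xi)|^2}{2g}\le\sum_{|j|\le N/G}e(2\xi g^3j^3)\sum_{m\ge1}w\Big(\frac{m+gj}N\Big)w\Big(\frac{m-gj}N\Big)e(6\xi gjm^2).
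\end{equation}
The term $j=0$ is $O(N)$.

For $j\ne0$ we express the sum over $m$ through $\theta$. Fix a smooth function $w_1$ which is supported in $[1/2,5]$ and equal to $1$ on $[1,4]$. For $u,t>0$ put
\[
\Phi_j(u,t)=w_1(t)\,e^{2\pi u}\,w\Big(\sqrt{u/t}+\frac{tGj}N\Big)w\Big(\sqrt{u/t}-\frac{tGj}N\Big),
\]
and put $\Phi_j(u,t)=0$ for $u\le0$. This function is supported in $[1/8,5]\times[1/2,5]$, and its derivatives are bounded uniformly for $|j|\le N/G$. By Fourier and Mellin inversion,
\[
\Phi_j(u,t)=\iint_{\R^2}\widehat\Phi_j(a,b)\,e(au)\,t^{ib}\,da\,db,\qquad \widehat\Phi_j(a,b)\ll_A(1+|a|+|b|)^{-A},
\]
uniformly in $j$. The product of the two weights in \eqref{diff} equals $\Phi_j(gym^2,g/G)e^{-2\pi gym^2}$. The sum over $m$ is therefore
\[
\frac12\iint_{\R^2}\widehat\Phi_j(a,b)\,(g/G)^{ib}\,\theta\big(g(6\xi j+ay+iy)\big)\,da\,db.
\]
The range $|a|>N^\epsilon$ contributes a negligible amount. We take $\xi=k\alpha$, sum over $g$ and $k$, and collect the terms with a given value of $h=kj$. By the divisor bound, there is a real number $a$ with $|a|\le N^\epsilon$ such that
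\begin{equation}\label{sample}
\sum_{k\le K}|S(k\alpha)|^2\lesssim KGN+\sum_{1\le|h|\le KN/G}\ \sup_{\beta,b\in\R}\Big|\sum_gg^{ib}e(\beta g^3)\theta(g\tau_h)\Big|,
\end{equation}
where $\tau_h=6\alpha h+ay+iy$. The first term is acceptable in \eqref{aim}, since $NGL\le W\le N^{3/2}$.

For fixed $\beta$ and $b$, the sum over $g$ is holomorphic in $\tau_h$. So it equals its mean value over the disc $\Delta_h=\{\tau:|\tau-\tau_h|\le y/2\}$. Let $\nu$ be the image on $\Z\backslash\HH$ of the sum of the restrictions of $\mu$ to these discs. Its total mass is $O(KN/G)$. On the discs we have $(G\im\tau)^{-1/4}\asymp N^{1/2}$. Hence \eqref{aim} will follow from
\begin{equation}\label{aim2}
\int T\,d\nu\lesssim KNL^{-1/2},\qquad T(\tau)=\sup_{\beta,b\in\R}\Big|\sum_g(G/g)^{1/4}g^{ib}e(\beta g^3)\Theta(g\tau)\Big|.
\end{equation}

\subsection{The distribution of the sample points}
\begin{lemma}\label{nu}
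We have $\nu(\mathcal A)\ll KNW^{-1}\mu(\mathcal A)$ for every measurable set $\mathcal A\subset\Z\backslash\HH$. Moreover
\begin{equation}\label{cusp}
\sum_g\int\hgt(g\tau)^{1/2}\,d\nu(\tau)\lesssim KN,\qquad \nu\{\tau:\hgt(\tau)>L^2\}\lesssim\frac{KN}{GL}.
\end{equation}
\end{lemma}

\begin{proof}
If $\Delta_h$ and $\Delta_{h'}$ meet modulo $1$, then $\|6\alpha(h-h')\|\le y$. By Lemma \ref{count} with $R=12KN/G$, each point lies in
\[
\ll1+\frac K{NG^2}+\frac{KN}{GQ}\ll\frac{KN}W
\]
of the discs. This proves the first assertion.

Now let $t=1$ or $t=g$, let $Y\ge1$, and suppose that $\hgt(t\tau)\ge Y$ for some $\tau\in\Delta_h$. Then $|ut\tau+v|\ll(ty/Y)^{1/2}$ for some integers $u,v$, not both zero. As $ty\ll N^{-2}$, we have $u\ne0$. Taking imaginary and real parts gives
\[
u\ll(tyY)^{-1/2},\qquad \|6\alpha htu\|\lesssim(ty/Y)^{1/2}.
\]
Since $|h|\le KN^3y$, the integer $n=6|htu|$ is counted in Lemma \ref{count} with $R\lesssim KN^3(ty/Y)^{1/2}$. Each $n$ arises from $\lesssim1$ triples $(h,t,u)$.

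For $t=g$ we may take $R\lesssim KN^2Y^{-1/2}$. The number of pairs $(h,g)$ is then
\[
\lesssim\frac{KN}Y+\frac{KN^2}{QY^{1/2}}\ll\frac{KN}{Y^{1/2}}.
\]
There are $O(KN)$ pairs in all, and $\hgt(g\tau)\ll N^2$. So a dyadic decomposition gives the first bound in \eqref{cusp}.

For $t=1$ and $Y=L^2$ we may take $R\lesssim KN^2G^{-1/2}L^{-1}$. The number of values of $h$ is then
\[
\lesssim\frac{KN}{GL^2}+\frac{KN^2}{QG^{1/2}L}\ll\frac{KN}{GL},
\]
which gives the second bound.
\end{proof}

Let $T_L$ be defined like $T$, with $\Theta_L$ in place of $\Theta$, and let $\Omega=\{\tau:\hgt(\tau)\le L^2\}$. By \eqref{thetabd} we have $\Theta-\Theta_L\ll L^{-1/2}\hgt^{1/2}$, so \eqref{cusp} gives
\[
\int|T-T_L|\,d\nu\lesssim KNL^{-1/2}.
\]
By \eqref{thetabd}, \eqref{cusp} and the Cauchy--Schwarz inequality,
\[
\int_{\Omega^c}T_L\,d\nu\ll\big(G\,\nu(\Omega^c)\big)^{1/2}\Big(\sum_g\int\hgt(g\tau)^{1/2}d\nu\Big)^{1/2}\lesssim KNL^{-1/2}.
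\]
It remains to bound the integral of $T_L$ over $\Omega$.

\subsection{Cauchy--Schwarz and large deviations}
Write $g=p\ell$, and apply the Cauchy--Schwarz inequality in $p$, keeping the sum over $\ell$ inside. This gives
\[
T_L(\tau)^2\ll P\sum_{\ell_1,\ell_2\sim L}B_{\ell_1,\ell_2}(\tau),
\]
where we use the definition \eqref{Bdef} also for $\ell_1=\ell_2$. By \eqref{thetabd} and \eqref{cusp}, the diagonal terms satisfy
\[
\sum_{\ell\sim L}\int B_{\ell,\ell}\,d\nu\le\sum_g\int|\Theta(g\tau)|^2d\nu\lesssim KN.
\]
For $\ell_1\ne\ell_2$, let $\mathcal E$ be the set in Theorem \ref{dev}. That theorem and Lemma \ref{nu} give
\[
\nu(\mathcal E)\lesssim\frac{KN}W\,L^{2r+9}P^{r+3}=\frac{KN}{GL^2}.
\]
The measure $\nu$ is supported in the strip $y/2\le\im\tau\le2y$. Using the trivial bound $B_{\ell_1,\ell_2}\ll PL$ on $\mathcal E$, we obtain
\[
\int_\Omega B_{\ell_1,\ell_2}\,d\nu\ll\frac PL\cdot\frac{KN}G+PL\,\nu(\mathcal E)\lesssim\frac{KN}{L^2}.
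\]
Summing over $\ell_1$ and $\ell_2$, we get $\int_\Omega T_L^2\,d\nu\lesssim PKN$. Hence
\[
\int_\Omega T_L\,d\nu\lesssim\Big(\frac{KN}G\cdot PKN\Big)^{1/2}=KNL^{-1/2}.
\]
This proves \eqref{aim2}.

\subsection{The choice of $r$}\label{choice}
We have $W=N^{1+\kappa}$, where
\[
\kappa=(4r+24)\eta+\frac9{2r-1}.
\]
If $\eta=1/1360$, take $r=38$. Then $\kappa=11/85+3/25<1/4$, and $L^9\le P$ because $9/680<2/75$. If $\eta=1/390$, take $r=21$. Then $\kappa=18/65+9/41<1/2-1/390$, and $L^9\le P$ because $3/65<2/41$. In both cases \eqref{cond} holds in the stated range of $K$, and the proof is complete. \qed

\section{The application: Proof of Theorem \ref{main}}

Suppose that $N$ is large and that the inequality has no solution. Put $H=N^{\sigma_s}$ and $K=HN^{10^{-6}}$. Let $\eta=1/1360$ if $s=1$, and $\eta=1/390$ otherwise. Write
\[
S_i(k)=|S(k\alpha_i)|,\qquad A_i(k)=N\fq(k\alpha_i)^{-1/3}.
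\]
Fix a smooth function $\phi$ supported in $[-1,1]$ with $\widehat\phi(0)=1$. The function $\sum_{k\in\Z}\widehat\phi(k/H)e(kx)$ vanishes when $\|x\|>1/H$. Therefore
\begin{equation}\label{zero}
\sum_{k\in\Z}\widehat\phi(k/H)\prod_{i=1}^sS(k\alpha_i)=0.
\end{equation}
The term $k=0$ is $\gg N^s$, and the terms with $|k|>K$ are negligible. So
\begin{equation}\label{large}
\sum_{k\le K}S_1(k)\cdots S_s(k)\gg N^s.
\end{equation}

If $Q(\alpha_i)\le N$, there is a $q\le N$ with $\|q\alpha_i\|\le K^{-1}N^{-2}$. Then $\|\alpha_iq^3\|\le1/K$, and we get a solution by taking $n_i=q$ and the other variables zero. Hence $Q(\alpha_i)>N$ for every $i$. Theorem \ref{ms} and \eqref{avq} now give
\begin{equation}\label{second}
\sum_{k\le K}S_i(k)^2\lesssim KN^{3/2-\eta},\qquad \sum_{k\le K}A_i(k)^3\lesssim KN^2.
\end{equation}
By \eqref{pointwise} we have $S_i\lesssim A_i+N^{3/4}$. Thus $S_i^3\lesssim A_i^3+N^{3/4}S_i^2$, and
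\begin{equation}\label{third}
\sum_{k\le K}S_i(k)^3\lesssim KN^{9/4-\eta}.
\end{equation}

\subsection{At most three variables}
For $s=1$, the Cauchy--Schwarz inequality, \eqref{large} and \eqref{second} give $N^{1/4+1/2720}\lesssim K$. For $s=2$ or $3$, H\"older's inequality and \eqref{large}--\eqref{third} give $N^{s/4+1/390}\lesssim K$. Both are false for large $N$, since
\[
\frac1{2800}+10^{-6}<\frac1{2720},\qquad \frac1{400}+10^{-6}<\frac1{390}.
\]

\subsection{Four variables}
We use the inequality $x_1x_2x_3x_4\le(\min_ix_i)\sum_ix_i^3$ for non-negative $x_i$. If $\fq(k\alpha_i)>N^{3/4}$ for some $i$, then $S_i(k)\lesssim N^{3/4}$. By \eqref{third}, such $k$ contribute $\lesssim KN^{3-\eta}$ to \eqref{large}, and this is $o(N^4)$. For the remaining $k$, \eqref{pointwise} gives $S_i(k)\ll A_i(k)$ for every $i$. So by \eqref{second},
\[
N^4\ll\sum_{k\le K}A_1(k)\cdots A_4(k)\lesssim KN^2\max_{k\le K}\min_iA_i(k).
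\]
Hence there is a $k\le K$ such that $\fq(k\alpha_i)\lesssim(K/N)^3$ for all $i$. For large $N$ this gives positive integers $q_i\le N^{1/100}$ with $\|kq_i\alpha_i\|\le N^{-3+1/100}$.

Put $q=kq_1q_2q_3q_4\le kN^{1/25}$. Then there are integers $a_i$ with
\[
\Big|\alpha_i-\frac{a_i}q\Big|\le k^{-1}N^{-3+1/100}\qquad(1\le i\le4).
\]
By Lemma \ref{cong}, there is a non-zero solution of $\sum a_in_i^3\equiv0\pmod q$ with $0\le n_i\ll q^{9/10}\le N^{0.94}$. It satisfies
\[
\Big\|\sum_{i=1}^4\alpha_in_i^3\Big\|\ll q^{27/10}k^{-1}N^{-3+1/100}\le K^{17/10}N^{-2.88}\le N^{-1.1}.
\]
For large $N$ this is a solution of the inequality in Theorem \ref{main}, contrary to our assumption. \qed

\begin{remark}\label{inhom}
In the inhomogeneous problem, \eqref{zero} acquires a factor $e(-k\beta)$, and \eqref{large} is unchanged. After that point we used the absence of solutions only twice. The first use excluded $\|q\alpha_i\|\le N^{-2}$ with $q\le N$. The second excluded $\|kq_i\alpha_i\|\le N^{-3+1/100}$ with $kq_i\le N^{1.02}$. If the $\alpha_i$ are algebraic irrationals, Roth's theorem excludes both for large $N$.
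\end{remark}

\end{document}
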